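\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\GO}{G_{\mathcal O}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
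\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Congruence counting in geometrically finite semigroups]{Congruence Counting in Geometrically Finite Semigroups of $\SO(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the elements of a Zariski dense geometrically finite semigroup of integral matrices in a norm ball and a residue class, with a power saving. The semigroup may have relations and parabolic elements, the modulus is arbitrary, and the error term does not depend on the modulus. This extends the theorems of Magee--Oh--Winter and Sarkar on Schottky and continued fractions semigroups. For $n=2$ it covers every finitely generated Zariski dense subsemigroup of $\SL_2(\Z)$, while for $n=3$ the corresponding statement is false. For continued fractions semigroups with infinite alphabets, we determine exactly when the formula holds. The main new step is a renewal coding of the elements of a semigroup which has no ping-pong structure.
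\end{abstract}

\maketitle

\section{Introduction}
We study how the elements of a semigroup of integral matrices are distributed among norm balls and residue classes. Magee--Oh--Winter \cite{MOW19} and Sarkar \cite{Sar21} did this for Schottky and continued fractions semigroups, whose elements correspond bijectively to the admissible words of a ping-pong system. Our aim is to do without such a system.

Let $n\geq2$. The ambient lattice $\GO$ is one of the following.
\begin{itemize}
\item $\tilde{\mathbf G}(\Z)$, where $\tilde{\mathbf G}$ is the simply connected cover of the special orthogonal group of $x_1^2+\dots+x_n^2-x_{n+1}^2$. Here $\OO=\Z$.
\item $\SL_2(\OO)$, with $\OO=\Z$ and $n=2$, or with $\OO=\Z[i]$ and $n=3$.
\end{itemize}
It acts on $\HH^n$, whose standard base point we call $o$. Put $\ell(g)=d(o,go)$ and $\|g\|^2=2\cosh\ell(g)$. This is the normalization of \cite[Section 14]{Sar21}, and on $\SL_2$ it is the Frobenius norm. Let $\pi_q$ be reduction modulo $q\in\OO$.

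Semigroups $\Gamma<\GO$ are taken to contain the identity, and Zariski density refers to the image in the real algebraic group $\SO(n,1)$. The \emph{critical exponent} of a set $E\subset\GO$ is the abscissa of convergence of its Poincar\'e series $\sum_{g\in E}e^{-s\ell(g)}$. We write $\delta$ for the critical exponent of $\Gamma$, which is positive if $\Gamma$ is Zariski dense. Lipschitz norms on $\overline{\HH^n}$ refer to the Euclidean metric of the ball model.

\begin{definition}[Geometrically finite semigroup]\label{def:GF}
A finitely generated semigroup $\Gamma<\GO$ is \emph{geometrically finite} if for every $K>0$ there is $K'>0$ with the following property. Whenever $\gamma\in\Gamma$ and $z\in\GO o$ is within distance $K$ of the segment $[o,\gamma o]$, we can write $\gamma=\alpha\beta$ with $\alpha,\beta\in\Gamma$ and $d(\alpha o,z)\leq K'$.
\end{definition}

For subgroups, this is relative quasiconvexity, which is equivalent to geometric finiteness \cite{Hru10}. By Lemma~\ref{lem:examples}, it holds for all the semigroups of \cite{MOW19,Sar21}. It also holds whenever the generators map a closed half space into its interior, however much the images overlap. Our main result is the following.

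\begin{theorem}\label{thm:main}
Let $\Gamma<\GO$ be a Zariski dense geometrically finite semigroup. There is $\epsilon\in(0,\delta)$ such that for every $\gamma_0\in\GO$ there are a nonzero finite measure $m$ on the limit set of $\Gamma$ and a constant $C>0$ with
\begin{multline}\label{eq:main}
\Bigg(\sum_{x\in\pi_q(\Gamma)}\Bigg|\sum_{\substack{\gamma\in\Gamma,\ \pi_q(\gamma)=x\\ \|\gamma\gamma_0\|\leq R\|\gamma_0\|}}F(\gamma\gamma_0o)-m(F)\frac{R^{2\delta}}{\#\pi_q(\Gamma)}\Bigg|^2\Bigg)^{1/2}\\
\leq C\|F\|_{\Lip}R^{2(\delta-\epsilon)}
\end{multline}
for all Lipschitz functions $F$ on $\overline{\HH^n}$, all nonzero $q\in\OO$, and all $R\geq1$.
\end{theorem}

Each element of $\Gamma$ is counted once, regardless of how many words represent it. For $n=2$ geometric finiteness is automatic, which gives the next statement.

\begin{corollary}
Let $\Gamma<\SL_2(\Z)$ be any finitely generated Zariski dense semigroup. There are $C_0,\epsilon>0$ such that, uniformly in $q\in\N$ and $x\in\pi_q(\Gamma)$,
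\[
\#\{\gamma\in\Gamma:\|\gamma\|\leq R,\ \pi_q(\gamma)=x\}=C_0\frac{R^{2\delta}}{\#\pi_q(\Gamma)}+O\big(R^{2(\delta-\epsilon)}\big).
\]
\end{corollary}

\begin{remark}
The corollary is false for $\SL_2(\Z[i])$, so geometric finiteness cannot be dropped from Theorem~\ref{thm:main}. Since the Whitehead link complement fibers over the circle, a finite index subgroup of $\SL_2(\Z[i])$ has a surjection $\chi$ onto $\Z$ with finitely generated kernel $\Gamma$. This kernel is Zariski dense, and $\delta=2$ because $\Z$ is amenable \cite{Rob05}. For every $k$, it lies in the lattice $\chi^{-1}(k\Z)$, which has $(c/k+o(1))R^4$ elements of norm at most $R$. So $\Gamma$ has only $o(R^{2\delta})$ such elements.
\end{remark}

\begin{remark}
Here is how Theorem~\ref{thm:main} compares with earlier work.
\begin{enumerate}
\item \cite[Theorem 1.1]{Sar21} treats Schottky semigroups, and continued fractions semigroups with finite alphabets. There, $F$ is locally constant near the limit set, and the error term for a single class carries a power of the norm of $q$. The modulus is coprime to a fixed $q_0$ and, if $n=3$, square-free. The case $n=2$ is due to \cite{MOW19}, which builds on \cite{Lal89,BGS11}.
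\item For \emph{groups}, congruence counting follows from uniform spectral gaps or uniform exponential mixing; see \cite{BGS11,OW16} and, most recently, \cite{Sar26}. These results concern a quotient manifold, which a semigroup does not have.
\item We use the expansion theorem of He--de Saxc\'e \cite{HdS21}. It is quoted for all $\mathbb Q$-simple groups in \cite{TZ23}, but according to \cite{Sar26} the hypothesis needed is absolute simplicity, which excludes $n=3$. We therefore prove that case here, without claiming priority for it.
\end{enumerate}
Our $\epsilon$ is not explicit. For $n\geq3$ we also do not characterize the finitely generated semigroups which satisfy \eqref{eq:main}.
\end{remark}

Continued fractions semigroups owe their interest to Zaremba's conjecture \cite{BK14}. For $\mathcal A\subset\N+i\Z$, let $\Gamma_{\mathcal A}$ be generated by the products $g_ag_{a'}$ with $a,a'\in\mathcal A$, where $g_a=\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$. We take $n=2$ if $\mathcal A\subset\N$ and $n=3$ otherwise. Let $\theta_{\mathcal A}$ be the abscissa of convergence of $\sum_{a\in\mathcal A}|a|^{-2s}$. One always has $\delta\geq\theta_{\mathcal A}$.

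\begin{theorem}\label{thm:CF}
Let $\mathcal A\subset\N+i\Z$ be finite or infinite, with $\Gamma_{\mathcal A}$ Zariski dense. The conclusion of Theorem~\ref{thm:main} holds for $\Gamma_{\mathcal A}$ if and only if $\delta>\theta_{\mathcal A}$.
\end{theorem}

This inequality is known as strong regularity. Under it, Pollicott--Urba\'nski \cite{PU17} obtained counting asymptotics with neither error terms nor congruence conditions.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
We show that, outside a set of smaller critical exponent, the elements of $\Gamma$ factor essentially uniquely as $ps_1\cdots s_kt$. The letters $s_i$ come from a countable alphabet with an exponential tail, and they need not belong to $\Gamma$. We cut the segment $[o,\gamma o]$ where it crosses translates of a Markov rectangle, built like the nice sets of Rivera-Letelier \cite{Riv07}. Geometric finiteness implies that membership in $\Gamma$ is decided by a finite automaton reading the pieces, as in Benois's theorem for free groups \cite{Ben69}. The semigroup law singles out a maximal state of this automaton. We prove that it recurs exponentially fast and that its loops generate the whole group $\langle\Gamma\rangle$. The second fact gives equidistribution for all moduli.

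We then twist the transfer operator by a single unitary representation which contains all congruence levels, so that no constant depends on $q$. For small frequencies we argue with almost invariant vectors (compare \cite{Dou19}), and return trajectory subgroups are not needed. For large frequencies we adapt the Dyatlov--Jin version \cite{DJ18} of Dolgopyat's method \cite{Dol98}; see also \cite{BLT23}. Long letters are controlled by large deviations, as in \cite{LPS23}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects geometric facts and Section~\ref{sec:coding} constructs the coding. The spectral bounds are stated in Section~\ref{sec:operators}. Sections~\ref{sec:small} and~\ref{sec:expansion} deal with small frequencies and expansion, and Section~\ref{sec:large} with large frequencies. Theorems~\ref{thm:main} and~\ref{thm:CF} are deduced in Section~\ref{sec:count}.

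\section{Preliminaries}\label{sec:prelim}
Unless stated otherwise, we use the ball model with $o=0$. Let $|g'(x)|$ be the conformal factor of $g$, and put $\{x,y\}^2=|x-y|^2+(1-|x|^2)(1-|y|^2)$. We recall that
\begin{equation}\label{eq:mobius}
\begin{aligned}
|g'(x)|&=\frac{1-|go|^2}{\{x,g^{-1}o\}^2},& |gx-gy|^2&=|g'(x)||g'(y)||x-y|^2,\\
1-|gx|^2&=|g'(x)|(1-|x|^2),& 1-|go|^2&=\frac4{\|g\|^2+2}.
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{eq:cancel}
e^{\ell(uv)}\asymp e^{\ell(u)+\ell(v)}\{u^{-1}o,vo\}^2.
\end{equation}
So if $u^{-1}o$ and $vo$ range over sets with disjoint closures, then $uo$ stays within bounded distance of $[o,uvo]$. We also use the \emph{convergence property}: if $g_jo$ and $g_j^{-1}o$ tend to boundary points $\xi$ and $\eta$, then $g_j\to\xi$ uniformly on compact subsets of $\overline{\HH^n}\setminus\{\eta\}$.

Throughout, $\Delta=\langle\Gamma\rangle$ is the group generated by $\Gamma$, and $Z$ is the kernel of its action on $\HH^n$. It is central and has order at most $2$. We write $\Lambda^\pm$ for the limit set of $\Gamma^{\pm1}$.

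\begin{lemma}\label{lem:dense}
Let $\Gamma<\GO$ be a Zariski dense semigroup.
\begin{enumerate}
\item For each open $V\subset\overline{\HH^n}$ meeting $\Lambda^\pm$, there is a finite set $\mathcal U\subset\Gamma^{\pm1}$ such that $\mathcal Uz$ meets $V$ for every $z\in\overline{\HH^n}$.
\item No nonempty relatively open subset of $\Lambda^\pm$ lies in an affine hyperplane of $\R^n$. Hence $\Lambda^\pm$ is perfect, and its points with stabilizer $Z$ in $\Delta$ are dense.
\item If open sets $V^\pm$ meet $\Lambda^\pm$, there is a finite set $\mathcal U\subset\Gamma$ such that, for all but finitely many $\gamma\in\Gamma$, some $\hat\gamma\in\mathcal U\gamma\mathcal U$ satisfies $\hat\gamma^{\pm1}o\in V^\pm$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) and (2) we treat the plus sign. Take $\gamma_j\in\Gamma$ with $\gamma_jo\to\xi\in V\cap\Lambda^+$ and $\gamma_j^{-1}o\to\eta$, and take $\gamma\in\Gamma$ with $\gamma\eta\neq\eta$. Then $\{\gamma_j,\gamma_j\gamma\}$ satisfies (1) for large $j$.

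If $V\cap\Lambda^+$ were in a hyperplane, (1) would put $\Lambda^+$ in finitely many proper subspheres. But $\Lambda^+$ contains a $\Gamma$-orbit, which is Zariski dense in the sphere. The rest of (2) follows from Baire's theorem.

For (3), use (1) to put $u\gamma o$ and $(\gamma u')^{-1}o$ in fixed compact subsets of $V^+$ and $V^-$, and let $\hat\gamma=u\gamma u'$. This works because points near the boundary at bounded hyperbolic distance are close in the Euclidean metric.
\end{proof}

\begin{lemma}\label{lem:examples}
A finitely generated semigroup $\Gamma<\GO$ is geometrically finite if every $\gamma\in\Gamma$ is a product of $O(1+\ell(\gamma))$ generators, or if $n=2$.
\end{lemma}
\begin{proof}
In the first case, shortest words trace uniform quasigeodesics, and the Morse lemma applies.

Let $n=2$. Joining the orbit points of the successive prefixes of a word for $\gamma$ gives a path from $o$ to $\gamma o$ in a fixed metric neighborhood $W$ of $\GO o$. Suppose Definition~\ref{def:GF} fails for some $K$, and translate $z$ to $o$. We obtain paths in $W$ which avoid the ball of radius $j$ about $o$, and whose endpoints $x_j,y_j$ satisfy $d(o,[x_j,y_j])\leq K$. Along a subsequence, $x_j$ and $y_j$ converge to distinct points of the circle. Choose two cusps of $\GO$ separating these points. The geodesic joining the cusps meets $W$ in a bounded set, yet the paths cross it for all large $j$. This is a contradiction.
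\end{proof}

The first condition holds for Schottky semigroups, by comparison with the Schottky group. It also holds if the generators map a closed half space of $\overline{\HH^n}$ into its interior, since a word of length $k$ then gives $k$ nested and uniformly separated hyperplanes. For $\Gamma_{\mathcal A}$ with $\mathcal A$ finite, one can use $\{\Re z\geq-1/2\}$ in the upper half space model.

Fix a $\GO$-invariant family of open horoballs which have disjoint closures and miss $o$, such that $\GO$ acts cocompactly on their complement. Points of the complement are called \emph{thick}. They lie within some distance $K_0$ of $\GO o$. Each horoball is preserved by a group of translations $\Pi\cong\Z^{n-1}$ in $\GO$ which is cocompact on its boundary. We call the sets $\Pi b$, $b\in\GO$, \emph{cusp cosets}.

\section{Coding the semigroup}\label{sec:coding}
For $\cS\subset\Delta$, let $\cS^k$ be the set of words of length $k$ and $\cS^*$ the set of all words, including the empty one. We use the same letter for a word and its product.

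\begin{definition}[Renewal decomposition]
A \emph{renewal decomposition} of $\Gamma$ consists of sets $\cE,\cP,\cS,\cT\subset\Delta$ and a number $\kappa\in(0,1]$ such that:
\begin{itemize}
\item[(R1)] $1_\Gamma=1_\cE+\sum_{k\geq0}\kappa^{k+1}\,1_\cP*1_\cS^{*k}*1_\cT$ as functions on $\Delta$;
\item[(R2)] $\cS$ generates the group $\Delta$, and no nonempty word in $\cS$ equals $e$;
\item[(R3)] $\ell(uv)=\ell(u)+\ell(v)+O(1)$ for $u\in\cS^*\cup\cP\cS^*$ and $v\in\cS^*\cup\cS^*\cT$;
\item[(R4)] the critical exponent of $\cE\cup\cP\cup\cS\cup\cT$ is less than $\delta$.
\end{itemize}
\end{definition}

The weight $\kappa$ only accounts for the center. This section proves the following theorem, whose hypotheses are in force until the end of the section.

\begin{theorem}\label{thm:coding}
Every Zariski dense geometrically finite semigroup $\Gamma<\GO$ has a renewal decomposition.
\end{theorem}

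\subsection{Markov rectangles}
\begin{lemma}\label{lem:rectangle}
Let $\xi^\pm$ be distinct boundary points such that the stabilizer of $\xi^+$ in $\Delta$ is $Z$. There are arbitrarily small open neighborhoods $U^\pm\subset\overline{\HH^n}$ of $\xi^\pm$ for which
\[
\cF=\{g\in\Delta\setminus Z:gU^+\subset U^+,\ g^{-1}U^-\subset U^-\}
\]
has the following properties.
\begin{enumerate}
\item If $g\in\Delta$ and $gU^\pm\cap U^\pm\neq\varnothing$ for both signs, then $g\in Z\cup\cF\cup\cF^{-1}$.
\item Every $g\in\cF$ is $\frac1{100}$-Lipschitz on $U^+$. In particular $\cF\cF\subset\cF$.
\item The sets $U^+\cup\cF o$ and $U^-\cup\cF^{-1}o$ have disjoint closures.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in $\Delta/Z$. Let $r$ be small, and let $B^\pm(t)$ be the open ball of radius $tr$ about $\xi^\pm$ in $\overline{\HH^n}$. Call $g\neq e$ a \emph{return} if there are $x^\pm\in B^\pm(10)$ with $gx^\pm\in B^\pm(10)$. As $r\to0$, returns satisfy $\ell(g)\to\infty$ and, by \eqref{eq:mobius}, $|g'(x^+)||g'(x^-)|\to1$. Hence $g^{-1}o$ is close to one of $\xi^\pm$, and then $go$ is close to the other. Call $g$ \emph{forward} if $go$ is close to $\xi^+$. Exactly one of $g^{\pm1}$ is forward. For a forward return, \eqref{eq:mobius} gives $\lambda(g)\leq1/100$ such that $|g'|$ on $B^+(10)$ and $|(g^{-1})'|$ on $B^-(10)$ take values in $[\lambda(g)/2,\lambda(g)]$.

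Let $\mathcal C$ consist of $e$ and the forward returns $g$ with $g^{-1}\xi^-\in B^-(3+5\lambda(g))$. Call $g,h$ \emph{adjacent} if $gB^+(1)$ meets $hB^+(1)$. We claim that
\begin{equation}\label{eq:chain}
g_kB^+(1)\subset B^+(2)
\end{equation}
for each chain $e=g_0,g_1,\dots,g_k$ of distinct, successively adjacent elements of $\mathcal C$.

We use induction on $k$. Let $g=g_i$ maximize $\lambda$ among $g_1,\dots,g_k$, and put $h_j=g^{-1}g_j$. Moving outward from $j=i$ within $1\leq j\leq k$, we show that $h_j\in\mathcal C$ and $h_jB^+(1)\subset B^+(2)$. By the preceding step, some $x\in B^+(1)$ has $h_jx\in B^+(2)$. Also $h_j^{-1}$ maps $g^{-1}\xi^-\in B^-(4)$ to $g_j^{-1}\xi^-\in B^-(4)$. So $h_j$ is a return. It is forward, because $|h_j'(x)|=|g_j'(x)|/|g'(h_jx)|\leq2$. The same identity gives $\lambda(g_j)\leq\lambda(h_j)/50$. Thus
\[
|h_j^{-1}\xi^--\xi^-|<\big(4\lambda(h_j)+3+5\lambda(g_j)\big)r\leq(3+5\lambda(h_j))r,
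\]
and $h_j\in\mathcal C$. The induction hypothesis, applied to the shorter chain $h_i,\dots,h_j$, gives the inclusion. Consequently all the sets $g_jB^+(1)$ with $j\geq1$ lie in $gB^+(2)$. This set meets $B^+(1)$ and has diameter at most $r/25$, which proves \eqref{eq:chain}. The symmetric statement holds at $\xi^-$.

Now let $\mathcal G_0=\{e\}$ and $U_t^\pm=\mathcal G_t^{\pm1}B^\pm(1)$. Let $\mathcal G_{t+1}\supset\mathcal G_t$ be the monoid generated by the forward returns $g$ with $gU_t^\pm\cap U_t^\pm\neq\varnothing$ for both signs. Assume inductively that $U_t^\pm\subset B^\pm(2)$ and that $\mathcal G_t$ is connected under adjacency, at $\xi^+$ and symmetrically at $\xi^-$. A generator $g$ of $\mathcal G_{t+1}$ satisfies $g^{\pm1}B^\pm(3)\subset B^\pm(3)$, so $\mathcal G_{t+1}\subset\mathcal C$. Moreover $\mathcal G_t\cup g\mathcal G_t$ is connected, so $g$ is joined to $e$ within $\mathcal G_{t+1}$. By left translation, $\mathcal G_{t+1}$ is connected. Hence $U^+_{t+1}\subset B^+(2)$ by \eqref{eq:chain}, and likewise at $\xi^-$.

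The sets $U^\pm=\bigcup_tU_t^\pm$ satisfy (1) by construction. An element of $\cF$ is a return which does not expand $U^+$, so it is forward. This gives (2) and (3).
\end{proof}

Given such a rectangle, put
\[
\cX=\{x\in\Delta:x^{-1}o\in U^-\},\qquad\cY=\{y\in\Delta:yo\in U^+\}.
\]
Then $\cX\cF\subset\cX$ and $\cF\cY\subset\cY$. By the convergence property, $\cF^{\pm1}o$ accumulates only on $\overline{U^\pm}$, and there are open neighborhoods $V^\pm$ of $\xi^\pm$ such that
\begin{equation}\label{eq:V}
g\in\Delta,\quad go\in V^+,\quad g^{-1}o\in V^-\quad\Longrightarrow\quad g\in\cF\cap\cX\cap\cY.
\end{equation}

A \emph{visit} of $\gamma$ to a pair of sets $O=(O^-,O^+)$ is an element $\alpha\in\Delta$ with $\alpha^{-1}o\in O^-$ and $\alpha^{-1}\gamma o\in O^+$. By \eqref{eq:cancel}, each $\gamma$ has finitely many visits to $U=(U^-,U^+)$. By Lemma~\ref{lem:rectangle}, these are totally ordered modulo $Z$, where $\alpha<\alpha'$ means $\alpha^{-1}\alpha'\in\cF$.

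\subsection{A growth gap}
We call $O$ a \emph{window} if $O^\pm$ are neighborhoods of distinct points $\zeta^\pm\in\Lambda^\pm$. Let $\Gamma(O,k)$ be the set of $\gamma\in\Gamma$ with at most $k$ visits to $O$. The arguments in this subsection are in the spirit of \cite{DOP00,Yan19}.

\begin{lemma}\label{lem:converge}
For every window $O$ and every $k$, the Poincar\'e series of $\Gamma(O,k)$ converges at $\delta$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:dense}(2), there is a Markov rectangle about points of $\Lambda^\pm$ with $\overline{U^\pm}$ in the interior of $O^\pm$. Discard finitely many elements of $\Gamma(O,k)$. Lemma~\ref{lem:dense}(3) and \eqref{eq:V} then give a boundedly many-to-one map $\gamma\mapsto\hat\gamma=u\gamma u'\in\Gamma\cap\cF\cap\cX\cap\cY$. Suppose $\hat\gamma=xy$ with $x\in\cX\cup\cF$ and $y\in\cY\cup\cF$. If $\ell(x)$ and $\ell(y)$ exceed a fixed constant, then $u^{-1}x$ is a visit of $\gamma$ to $O$. So the number of these factorizations is bounded by some $k'$.

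Consider $g=\hat\gamma_1\cdots\hat\gamma_j\in\Gamma$. Its $j-1$ proper partial products are visits to $U$. By the total ordering, any other visit either agrees with one of them modulo $Z$ or comes from such a factorization of some $\hat\gamma_i$. Thus $g$ has at most $(k'+2)j$ visits, and so arises from at most $2^{(k'+2)j}$ tuples $(\hat\gamma_i)$. The triangle inequality now gives
\[
\Big(\sum_{\gamma\in\Gamma(O,k)}e^{-s\ell(\gamma)}\Big)^j\leq C^j\sum_{g\in\Gamma}e^{-s\ell(g)}\qquad(\delta<s<\delta+1),
\]
with $C$ independent of $j$ and $s$. Take $j$th roots, let $j\to\infty$, and then let $s\downarrow\delta$.
\end{proof}

\begin{lemma}\label{lem:cusp}
The intersection of $\Gamma$ with a cusp coset $\Pi b$ has critical exponent less than $\delta$.
\end{lemma}
\begin{proof}
Let $H$ be the horoball of $\Pi$. For $p\in\Pi$, the segment $[o,pbo]$ lies deep in $H$ except near its ends. So $pb$ has boundedly many visits to any window whose two sets have disjoint closures. By Lemma~\ref{lem:converge}, it suffices to show that $\Gamma\cap\Pi b$ is finite or that its Poincar\'e series diverges at its own critical exponent.

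The nearest point projection $\pr$ onto $\overline H$ is $1$-Lipschitz. There is an absolute $K_1$ such that $[z,z']$ passes within $K_1$ of $\pr z'$ whenever $d(\pr z,\pr z')\geq K_1$. Let $K'$ correspond to $K_0+K_1$ in Definition~\ref{def:GF}, and put $K_2=K'+K_0+d(o,H)$.

Write $\gamma\in\Gamma\cap\Pi b$ as a word in the generators. Let $\gamma_j$ be its prefixes and $z_j=\pr(\gamma_jo)\in\partial H$. Starting with $\alpha_0=e$ and $j_0=0$, we construct $\alpha_i$ and $j_i$ such that
\[
\alpha_{i-1}^{-1}\alpha_i\in\Gamma,\qquad\alpha_i^{-1}\gamma_{j_i}\in\Gamma,\qquad d(\alpha_io,z_{j_i})\leq K_2.
\]
Let $j_{i+1}$ be the first $j>j_i$ with $d(z_j,z_{j_i})\geq K_1+K_2$. For this $j$, the segment $[\alpha_io,\gamma_jo]$ passes within $K_1$ of the thick point $z_j$. Applying Definition~\ref{def:GF} to $\alpha_i^{-1}\gamma_j\in\Gamma$ gives $\alpha_{i+1}$. If there is no such $j$, we finish with the step $\alpha_i^{-1}\gamma\in\Gamma$.

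All these steps have bounded length, and the $\alpha_i$ lie in a fixed finite union of cosets $\Pi b'$. Conversely, any product of steps from $\Gamma$ lies in $\Gamma$. Hence $\{p\in\Pi:pb\in\Gamma\}$ is the set of sums of labels along the paths between two vertices of a finite directed graph labeled by $\Pi$. Such a set is a finite union of sets $p_0+\Z_{\geq0}p_1+\dots+\Z_{\geq0}p_r$ \cite{ES69}. If it is infinite, it therefore has $\asymp T^d$ elements of Euclidean norm at most $T$, for some integer $d\geq1$. Since $\ell(pb)=2\log(1+|p|)+O(1)$, the series diverges at its critical exponent $d/2$.
\end{proof}

\begin{proposition}\label{pro:gap}
For every window $O$ and every $k$, the critical exponent of $\Gamma(O,k)$ is less than $\delta$.
\end{proposition}
\begin{proof}
Let $K'$ correspond to $K_0+1$ in Definition~\ref{def:GF}, put $K=K'+K_0$, and let $L>K+1$. For $\gamma\in\Gamma(O,k)$, put $z_0=o$. Let $z_{i+1}$ be the first thick point of $[z_i,\gamma o]$ at distance at least $L$ from $z_i$, stopping when $d(z_i,\gamma o)<L$.

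Put $\alpha_0=e$, and suppose that $\alpha_i^{-1}\gamma\in\Gamma$ and $d(\alpha_io,z_i)\leq K$. Since triangles are $1$-slim, $z_{i+1}$ is within $1$ of $[\alpha_io,\gamma o]$. Definition~\ref{def:GF} gives $\alpha_{i+1}$ with the same two properties and with $e_{i+1}=\alpha_i^{-1}\alpha_{i+1}\in\Gamma$. Thus $\gamma=e_1\cdots e_j\beta$, where
\[
\ell(\beta)\leq L+K,\qquad\ell(e_i)\geq L-2K,\qquad\sum_i\ell(e_i)\leq\ell(\gamma)+2Kj.
\]
Let $E_L$ be the set of all the pieces $e_i$ obtained as $\gamma$ varies. Beyond its initial part of length $L$, the segment $[z_i,z_{i+1}]$ runs through a single horoball and ends on its boundary. So $E_L$ lies in finitely many cusp cosets, and has critical exponent less than $\delta$ by Lemma~\ref{lem:cusp}.

Suppose two points lie within $K$ of two successive points of a segment, and tend to $\zeta^-$ and $\zeta^+$ respectively. Then the endpoints of the segment also tend to $\zeta^-$ and $\zeta^+$. Hence there is a window $O_1$, independent of $L$, such that each visit $\alpha$ of $e_{i+1}$ to $O_1$ gives a visit $\alpha_i\alpha$ of $\gamma$ to $O$. Thus $E_L\subset\Gamma(O_1,k)$. By Lemma~\ref{lem:converge}, we can choose $L$ so large that
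\[
e^{2Ks}\sum_{g\in E_L}e^{-s\ell(g)}<1
\]
at $s=\delta$. By continuity this also holds at some $s<\delta$. Summing over $j$ shows that the Poincar\'e series of $\Gamma(O,k)$ converges at this $s$.
\end{proof}

\subsection{A recurrent state}
Choose $\xi^+\in\Lambda^+$ with stabilizer $Z$, choose $\xi^-\in\Lambda^-\setminus\Delta\xi^+$, and fix a Markov rectangle about them. Lemma~\ref{lem:dense}(3) gives $h_j\in\Gamma$ with $h_j^{\pm1}o\to\xi^\pm$. By \eqref{eq:V} and the choice of $\xi^-$, for each $g\in\Delta$,
\begin{equation}\label{eq:h}
h_j,\ h_jgh_j\in\cF\cap\cX\cap\cY\qquad\text{for all large }j.
\end{equation}

For $x\in\Delta$ define $f(x)=\{y\in\cY:xy\in\Gamma\}$. We call the sets $f(x)$ with $x\in\cX$ \emph{states}. For $x\in\cX$ and $y\in\cY$, the point $xo$ is within bounded distance of $[o,xyo]$. So Definition~\ref{def:GF} gives a finite set $C_0\subset\Delta$ such that $xy\in\Gamma$ if and only if $xc\in\Gamma$ and $c^{-1}y\in\Gamma$ for some $c\in C_0$. Thus $f(x)$ is determined by $\{c\in C_0:xc\in\Gamma\}$, and \emph{there are finitely many states}. The semigroup $\cF$ acts on them by $\tau\cdot g=\{y\in\cY:gy\in\tau\}$, so that $f(x)\cdot g=f(xg)$.

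Since $\Gamma$ is a semigroup, $f(x)\subset f(\gamma x)$ for all $\gamma\in\Gamma$ and $x\in\Delta$. Among the elements of $\Gamma\cap\cF\cap\cX$, choose $w$ for which $\cY_0=f(w)$ is maximal under inclusion. For $\gamma\in\Gamma$ we have $f(w)\subset f(\gamma h_jw)\subset f(h_j\gamma h_jw)$. So \eqref{eq:h} and maximality give
\begin{equation}\label{eq:reset}
f(\gamma h_jw)=\cY_0\qquad\text{for all large }j.
\end{equation}
Put
\begin{gather*}
\cX_0=\{x\in\cX:f(x)=\cY_0\},\qquad\cF_0=\{g\in\cF:\cY_0\cdot g=\cY_0\},\\
Z_0=\{c\in Z:c\cY_0=\cY_0\}.
\end{gather*}
Then $\cX_0\cY_0\subset\Gamma$, $\cX_0\cF_0\subset\cX_0$, and $\cF_0\cY_0\subset\cY_0$. Also $h_j\in\cY_0$ for large $j$. A \emph{renewal} of $\gamma\in\Gamma$ is a visit to $U$ which lies in $\cX_0$. Equivalently, it is an element $x\in\cX_0$ with $x^{-1}\gamma\in\cY_0$.

\begin{lemma}\label{lem:renewal}
For every $k$, the set of $\gamma\in\Gamma$ with at most $k$ renewals has critical exponent less than $\delta$.
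\end{lemma}
\begin{proof}
We find a window which forces a renewal from every state. Let $\cX'$ be the set of $x\in\cX$ for which $x^{-1}\Lambda^-$ meets $U^-$. It contains $h_j$ for large $j$. Let $\tau_1,\dots,\tau_r$ be the states of the elements of $\cX'$. Put $W_0=w$. If some $g\in\cF$ satisfies $\tau_i\cdot W_{i-1}g=\cY_0$, put $W_i=W_{i-1}g$. Otherwise put $W_i=W_{i-1}$. Let $W=W_r$.

By induction, starting from \eqref{eq:reset}, some $x_0\in\cX'$ has $f(x_0W)=\cY_0$. Then $x_0Wh_j\in\Gamma$ for large $j$, so $x_0W\xi^+\in\Lambda^+$. Choose $\zeta\in U^-\cap x_0^{-1}\Lambda^-$. Each of $\Lambda^-$ and $\Gamma\xi^+$ has at least two points. The convergence property therefore gives neighborhoods $O^-\subset U^-$ of $\zeta$ and $O^+\subset U^+$ of $\xi^+$ such that, for $x,y\in\Delta$,
\[
x^{-1}o\in O^-\Longrightarrow x\in\cX',\qquad yo\in O^+\Longrightarrow y\Gamma\xi^+\cap V^+\neq\varnothing.
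\]

The pair $(x_0O^-,x_0WO^+)$ is a window. Let $\alpha$ be a visit of $\gamma\in\Gamma$ to it. Then $\gamma=xWy$, where $x=\alpha x_0\in\cX'$ and $yo\in O^+$. Say $f(x)=\tau_i$. Choose $u\in\Gamma$ with $yu\xi^+\in V^+$. For large $j$, \eqref{eq:V} gives $yuh_j\in\cF$, and \eqref{eq:reset} gives
\[
\tau_i\cdot Wyuh_jw=f(\gamma uh_jw)=\cY_0.
\]
So the first alternative occurred at step $i$, and $\alpha x_0W_i$ is a renewal of $\gamma$. Hence an element with at most $k$ renewals has at most $rk$ visits to the window. Proposition~\ref{pro:gap} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coding}]
Put $\kappa=1/\#Z_0$ and
\[
\cE=\Gamma\setminus\cX_0\cY_0,\quad\cP=\cX_0\setminus\cX_0\cF_0,\quad\cS=\cF_0\setminus\cF_0\cF_0,\quad\cT=\cY_0\setminus\cF_0\cY_0.
\]
Any two renewals $x,x'$ of $\gamma\in\Gamma$ satisfy $x^{-1}x'\in Z_0\cup\cF_0\cup\cF_0^{-1}$. So if $\gamma\notin\cE$, its renewals form $k+1$ totally ordered cosets of $Z_0$, for some $k\geq0$. Taking partial products identifies the factorizations $\gamma=ps_1\cdots s_{k'}t$, where $p\in\cP$, $s_i\in\cS$ and $t\in\cT$, with the maximal chains of renewals. There are $\kappa^{-k-1}$ of these, all with $k'=k$. This proves (R1).

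By Lemma~\ref{lem:rectangle}(2), no nonempty word in $\cS$ is trivial. By the same contraction, repeated splitting of an element of $\cF_0$ must stop, so each such element is a word in $\cS$. For $g\in\Gamma\cap\cF$, maximality gives $f(wgw)=\cY_0$, that is, $gw\in\cF_0$. Hence $g=(g^2w)(gw)^{-1}\in\langle\cS\rangle$. By \eqref{eq:h}, the set $\Gamma\cap\cF$ generates $\Delta$. This proves (R2).

Property (R3) follows from Lemma~\ref{lem:rectangle}(3) and \eqref{eq:cancel}. Finally, $\cP$ and $\cT$ are nonempty because $\cX_0\cY_0$ is. Fix $p\in\cP$ and $t\in\cT$. The elements of $\cE$, $\cP t$, $p\cS t$ and $p\cT$ lie in $\Gamma$ and have at most four renewals. So Lemma~\ref{lem:renewal} gives (R4).
\end{proof}

\section{Congruence transfer operators and their spectral bounds}\label{sec:operators}
From now on, $\Gamma<\GO$ is any Zariski dense semigroup with a renewal decomposition. Fix $\delta_1\in(0,\delta)$ larger than the exponent in (R4).

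The prefixes of a word $w\in\cS^k$ are distinct elements by (R2), and they have length at most $\ell(w)+O(1)$ by (R3). So $\min_{\cS^k}\ell\to\infty$. Using (R3) again, there is $\theta\in(0,1)$ with $e^{-\ell(w)}\ll\theta^k$ for $w\in\cS^k$.

By \eqref{eq:cancel}, we have $\{u^{-1}o,vo\}\gg1$ for $u,v$ as in (R3). This persists if $vo$ is replaced by a point of the Euclidean $r$-neighborhood $D_0$ of $(\cS^*\cup\cS^*\cT)o$ in $\overline{\HH^n}$, for small $r$. Let $D$ be the closure of $\cS^*D_0$. It is compact and $\cS$-invariant. By the chain rule and \eqref{eq:mobius}, uniformly for $u\in\cS^*\cup\cP\cS^*$ we have on $D$
\begin{equation}\label{eq:distortion}
|u'|\asymp e^{-\ell(u)},\qquad\Lip(\log|u'|)\ll1,\qquad\Lip(u)\ll e^{-\ell(u)}.
\end{equation}
The limit sets $\Lambda_\cS^\pm$ of $(\cS^*)^{\pm1}$ are disjoint, and Lemma~\ref{lem:dense} applies to them by (R2). Every nonempty closed $\cS$-invariant subset of $D$ contains $\Lambda^+_\cS$.

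The sums $\kappa^k\sum_{w\in\cS^k}e^{-\sigma\ell(w)}$ are multiplicative in $k$ up to a bounded factor. So they are $\asymp\lambda(\sigma)^k$, uniformly for $\sigma\in[\delta_1,\delta+1]$, where $\log\lambda$ is convex with slopes at most $\log\theta$. By (R1), (R3) and (R4), the Poincar\'e series of $\Gamma$ converges at such a $\sigma$ exactly when $\lambda(\sigma)<1$. It follows that
\begin{equation}\label{eq:pressure}
\lambda(\delta)=1,\qquad\sum_{\gamma\in\Gamma}e^{-\sigma\ell(\gamma)}\asymp\frac1{1-\lambda(\sigma)}\asymp\frac1{\sigma-\delta}\quad\text{as }\sigma\downarrow\delta.
\end{equation}

\begin{definition}[Twisted transfer operator]
Let $\rho$ be a unitary representation of $\Delta$ on a Hilbert space $V$. For $s=\sigma+ib$ with $\sigma\geq\delta_1$, define $\cM_s$ on $\Lip(D,V)$ by
\[
\cM_sH(z)=\kappa\sum_{g\in\cS}|g'(z)|^s\rho(g)^{-1}H(gz).
\]
\end{definition}

This family is holomorphic in $s$. The iterate $\cM_s^k$ is the corresponding sum over $\cS^k$ with weight $\kappa^k$. Put $\|H\|_b=\|H\|_\infty+\Lip(H)/(1+|b|)$. By \eqref{eq:distortion}, for $\delta_1\leq\sigma\leq\delta+1$,
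\begin{equation}\label{eq:LY}
\|\cM_s^kH\|_b\ll\lambda(\sigma)^k\big(\|H\|_\infty+\theta^k\|H\|_b\big).
\end{equation}

\begin{theorem}\label{thm:spectral}
Suppose that $\rho$ is the trivial character or has no almost invariant vectors. There is $\epsilon_0\in(0,\delta-\delta_1)$ such that $(1-\cM_s)^{-1}$ is holomorphic on the strip $\delta-\epsilon_0\leq\sigma\leq\delta+1$, except for at most a simple pole at $\delta$ when $\rho$ is trivial. Its norm grows at most polynomially as $|b|\to\infty$ in this strip.
\end{theorem}

For congruence counting, we take $V=L^2_0(\Omega)$, the functions of mean zero on $\Omega=\varprojlim\pi_q(\Delta)$. This is permitted by the next theorem.

\begin{theorem}\label{thm:expansion}
A Zariski dense subgroup $\Delta<\GO$ has no almost invariant vectors in $L^2_0(\Omega)$.
\end{theorem}

By \cite[Th\'eor\`eme 1]{HdS21}, this conclusion holds for every subgroup of $\SL_d(\Z)$ whose Zariski closure is absolutely almost simple. That covers $n\neq3$. The case $n=3$ is proved in Section~\ref{sec:expansion}.

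\section{Small frequencies}\label{sec:small}
\begin{proposition}\label{pro:small}
The operator $1-\cM_{\delta+ib}$ is invertible if $b\neq0$, or if $b=0$ and $\rho$ has no almost invariant vectors.
\end{proposition}
\begin{proof}
For trivial $\rho$, the functions $\cM_\delta^k1$ are $\asymp1$ and uniformly Lipschitz. A limit of their Ces\`aro averages is a positive Lipschitz function $h$ fixed by this untwisted operator.

Suppose that $1$ is in the spectrum of $\cM_{\delta+ib}$. By \eqref{eq:LY} the spectral radius is at most $1$, so $1$ is an approximate eigenvalue. Take $H_j$ with $\|H_j\|_b=1$ and $(1-\cM_{\delta+ib})H_j\to0$. By \eqref{eq:LY}, $\liminf\|H_j\|_\infty>0$. As $D$ is compact, the $H_j$ define a nonzero Lipschitz function $H$, with values in an ultrapower of $V$, such that $\cM_{\delta+ib}H=H$.

Put $G=H/h$. Then $G(z)$ is a convex combination, with positive weights, of the vectors $|g'(z)|^{ib}\rho(g)^{-1}G(gz)$ for $g\in\cS$. So the set where $\|G\|$ is maximal is $\cS$-invariant, and it contains $\Lambda_\cS^+$. By strict convexity,
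\[
|w'(z)|^{-ib}G(z)=\rho(w)^{-1}G(wz)\qquad(z\in\Lambda_\cS^+,\ w\in\cS^*).
\]
The oscillation in $z$ of the right side tends to zero as $\ell(w)\to\infty$. Let $w^{-1}o\to y\in\Lambda_\cS^-$. By \eqref{eq:mobius}, the nonzero vector $|z-y|^{2ib}G(z)$ does not depend on $z\in\Lambda_\cS^+$.

If $b=0$, this vector is fixed by $\langle\cS\rangle=\Delta$, so $\rho$ has almost invariant vectors. If $b\neq0$, take distinct $y,y'\in\Lambda_\cS^-$. Then $|z-y|/|z-y'|$ takes a discrete set of values on $\Lambda_\cS^+$, so it is locally constant there. Its level sets on the sphere lie in hyperplanes, which contradicts Lemma~\ref{lem:dense}(2).
\end{proof}

This proves Theorem~\ref{thm:spectral} for $b$ in any bounded interval, as follows. For $\sigma>\delta$ use \eqref{eq:LY}. Near the line $\sigma=\delta$ use compactness and the openness of invertibility. There remains the point $s=\delta$ for trivial $\rho$. There \eqref{eq:LY} and the Arzel\`a--Ascoli theorem make $\cM_\delta$ quasicompact, so $(1-\cM_s)^{-1}$ is meromorphic near $\delta$. The pole is at most simple, because \eqref{eq:LY} and \eqref{eq:pressure} give $\|(1-\cM_\sigma)^{-1}\|\ll(\sigma-\delta)^{-1}$.

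\section{The expander machinery for $n=3$}\label{sec:expansion}
The group $\operatorname{Spin}(3,1)$ is isomorphic over $\mathbb Q$ to the restriction of scalars of $\SL_2$ from $\mathbb Q(i)$. So $\Delta$ contains a finitely generated Zariski dense subgroup $\Delta'$ of $\SL_2(\Z[i])$. Its closure $\Omega'$ is open in $\SL_2(\widehat{\Z[i]})$ by strong approximation \cite{Wei84}, and hence has finite index in $\Omega$. It suffices to prove Theorem~\ref{thm:expansion} for $\Delta'$. Indeed, almost invariant unit vectors for $\Delta$ then approach the finite dimensional space of $\Omega'$-invariant functions, and accumulate on a constant.

We thus assume that $\OO=\Z[i]$ and that $\Delta<\SL_2(\OO)$ is finitely generated. Let $\mu$ be the uniform measure on a finite symmetric generating set containing $e$. Write $G_a=\SL_2(\OO/a)$ and $K_a=\ker\pi_a$. The \emph{density of $A$ modulo $a$} is $\#\pi_a(A)/\#G_a$. The index of $\pi_a(\Delta)$ in $G_a$ is bounded. It is enough to consider moduli $q\in\N$. By \cite[Theorem 1]{SG19}, for each $L$ the Cayley graphs of $\pi_q(\Delta)$ are expanders as $q$ ranges over the integers in which every prime has exponent at most $L$. Following the strategy of Bourgain--Varj\'u \cite{BV12}, we prove a growth statement.

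\begin{proposition}\label{pro:growth}
For each $\tau>0$ there are $\varepsilon>0$ and $C\in\N$ such that the following holds for large $q$ and all $l\geq C\log q$. If $A\subset\Delta$ is symmetric and $\mu^{*l}(A)\geq q^{-\varepsilon}$, then $A^C$ has density at least $q^{-\tau}$ modulo $q$.
\end{proposition}

This implies Theorem~\ref{thm:expansion} by the Bourgain--Gamburd argument, as written out in \cite[\S\S1.1--1.2]{HdS21}. Namely, with the Balog--Szemer\'edi--Gowers theorem it gives $\|\pi_q(\mu^{*l})\|_2\leq q^\tau(\#\pi_q(\Delta))^{-1/2}$ for every $\tau>0$ and some $l\ll_\tau\log q$. One concludes by Parseval's formula, since every irreducible representation of $\Omega$ factors through a level $q$ for which its dimension is $\gg q^c$. This last fact is proved there for every connected, simply connected, semisimple Zariski closure.

We need a sum-product lemma. Its first step is modeled on Edgar--Miller \cite{EM03}. For $T\subset\OO$, put $T_0=\pm T\cup\{0,\pm1\}$ and $T_{l+1}=T_lT_l+T_lT_l+T_lT_l$.

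\begin{lemma}\label{lem:sumproduct}
For $c,\tau,C_2>0$ there are $C_1=C_1(c,\tau)$ and $l=l(c,\tau,C_2)$ such that the following holds for large integers $H$. Suppose that $T\subset\OO$ spans $\CC$ over $\R$, that $\#T\geq H^c$, and that $|t|\leq H$ for $t\in T$. Then $\#\pi_a(T_l)\geq H^{-C_1}|a|^{2-\tau}$ for all $a\in\OO$ with $0<|a|\leq H^{C_2}$.
\end{lemma}
\begin{proof}
Call a set of integers in $[1,H]$ \emph{$l$-independent} if it satisfies no nontrivial linear relation with coefficients in $T_l$. If $l\geq1$ and $j_1,\dots,j_d$ are $l$-independent, the sums $\sum t_ij_i$ with $t_i\in T$ are distinct and have modulus at most $dH^2$. This is impossible for $d=\lceil5/c\rceil$. The maximal size $d_l$ of an $l$-independent set containing $1$ is nonincreasing in $l$. So $d_l=d_{l+1}$ for some $1\leq l\leq\lceil5/c\rceil$. Take an $(l+1)$-independent set $j_1=1,j_2,\dots,j_d$ of that size.

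Each integer $j\in[1,H]$ satisfies $bj=\sum a_ij_i$ with $a_i,b\in T_l$ and $b\neq0$. If likewise $b'(j+1)=\sum a_i'j_i$, then
\[
\sum_i(ba_i'-b'a_i)j_i-bb'j_1=0.
\]
The coefficients are in $T_{l+1}$, so $a_i'/b'=a_i/b$ for $i\geq2$. By induction from $j=1$, these ratios vanish. Thus every integer in $[1,H]$ is a ratio of two elements of $T_l$. An arithmetic operation on such ratios raises $l$ by at most one. Some ratio of elements of $T$ equals $(u+iv)/w$ with integers $u,v,w$ of size at most $H^2$ and $v\neq0$. So for fixed $k$, every Gaussian integer of modulus at most $H^{k+2}$ is a ratio of elements of $T_{O(1)}$. Here and below, $O(1)$ depends only on $c$ and $k$, and we fix $k\geq\max(3,5/\tau)$.

Put $d=\lceil2k/c\rceil$. Choose $z_1,\dots,z_d$ independently and uniformly among the Gaussian integers with both coordinates in $[0,H^k)$. Two distinct tuples in $T^d$ give the same sum $\sum t_iz_i$ with probability at most $H^{-2k}$. So for some choice, $E=\sum z_iT$ has at least $H^{2k}/2$ elements. Its diameter is at most $B/2$, where $B=8dH^{k+1}$. Clearing denominators gives $b\neq0$ with $bE\cup\{b,bB\}\subset T_{O(1)}$. After multiplying $b$ by $(bB)^k$, we have $B^m\leq|b|<B^{m+1}$ with $k\leq m=O(1)$.

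The set $E'=E+BE+\dots+B^{m-1}E$ has $(\#E)^m\geq|b|^{2-5/k}$ elements and diameter less than $|b|$. Also $b^mE'\subset T_{O(1)}$. We may assume $|a|\geq2|b|$. Let $r\leq C_2$ be maximal with $2|b|^r\leq|a|$. Then $E''=E'+bE'+\dots+b^{r-1}E'$ has $(\#E')^r\geq(|a|/2|b|)^{2-5/k}$ elements. They are distinct modulo $a$, since the diameter is less than $|a|$. Finally, $b^mE''\subset T_l$ for a suitable $l(c,\tau,C_2)$, and multiplication by $b^m$ on $\OO/a$ has a kernel of size at most $|b|^{2m}=H^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:growth}]
It suffices to obtain density $q^{-O(\tau)}$. Write $q=q_sq_mq_b$, according as the exponent of a prime is at most $L$, in $(L,L^3]$, or larger than $L^3$. Let $L_0$ be large in terms of $\tau$. Among the values $L=L_0^{3^i}$, $0\leq i\leq\lceil1/\tau\rceil$, choose one with $q_m\leq q^\tau$. We take $\tau_1$, $\eta$ and $\varepsilon$ sufficiently small, in this order. The exponent $C$ may grow from line to line but is independent of $q$.

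For $l'\leq l$, some translate of $A$ has $\mu^{*l'}$-measure at least $q^{-\varepsilon}$. Replacing $A$ by $A^2$, we may therefore assume that $e\in A$ and that $\mu^{*2l'}(A)\geq q^{-2\varepsilon}$ for all $l'\leq l$.

\emph{Step 1: scalars.} The elements $\Ad g-1$, $g\in\Delta$, span $\End_\CC(\mathfrak{sl}_2(\CC))$ over $\R$. So they generate a finite index subgroup of the lattice $\End_\OO(\mathfrak{sl}_2(\OO))$. The lattice points of a real affine hyperplane lie in a level set of a primitive integral linear form $\phi$. For all large primes $p$, uniformly in $\phi$, the function $\phi\circ\Ad$ is nonconstant on $G_p$. Its level sets then have density $O(1/p)$ by the Lang--Weil bound. Use expansion modulo a prime $p\asymp e^{cl'}$ with $c$ small. It shows that every hyperplane has measure $O(e^{-cl'})$ under $\Ad_*\mu^{*2l'}$.

Let $A_\eta=\{g\in A:\|g\|\leq q^\eta\}$. Taking $l'\asymp\eta\log q$, we obtain $c=c(\mu)>0$ such that
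\begin{equation}\label{eq:escape}
\Ad(A_\eta)\text{ is not covered by }q^{c\eta}\text{ real affine hyperplanes}.
\end{equation}
This holds for any fixed $\eta\in(0,1)$ once $\varepsilon$ is small.

By \cite{For72}, there is a multilinear noncommutative polynomial over $\Z$ whose values on complex $3\times3$ matrices are scalar and not all zero. Since $\Ad(A_\eta)$ spans, we can fix all but one of its arguments in $\Ad(A_\eta)$ to get a nonzero linear form. Let $T\subset\OO$ be the set of values of this form on $\Ad(A_\eta)$. By \eqref{eq:escape}, Lemma~\ref{lem:sumproduct} applies with $H=q^{O(\eta)}$ and with $c$ independent of $\eta$. We obtain a set $T'\subset\OO$ such that:
\begin{itemize}
\item $T'$ has density at least $q^{-\tau_1}$ in $\OO/a$ whenever $0<|a|\leq q$;
\item each scalar in $T'$ is a sum of at most $C$ elements of $\pm\Ad(A^C)$.
\end{itemize}

\emph{Step 2: large exponents.} Put $q_1=\prod_{p^j\|q_b}p^{\lceil j/L^2\rceil}\leq q^{2/L^2}$. Apply \eqref{eq:escape} with $13/(cL^2)$ in place of $\eta$. The pigeonhole principle gives $g\in A^2\cap K_{q_1}$ with $g\neq e$ and $\|g\|\leq q^{O(1/L^2)}$. Let $a$ be the greatest common divisor of the entries of $g-1$. Then $q_b\mid a^{L^2}$ and $|a|\leq q^{O(1/L^2)}$.

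The map $1+a^jX\mapsto X$ identifies the layer $K_{a^j}/K_{a^{j+1}}$ with $\mathfrak g=\mathfrak{sl}_2(\OO/a)$. It turns conjugation into $\Ad$ and commutators into brackets. The image of $g$ in the first layer is a primitive vector. By \eqref{eq:escape}, nine elements of $\Ad(A_\eta)$ span an $\OO$-module containing $a_0\End_\OO(\mathfrak{sl}_2(\OO))$, where $0<|a_0|\leq q^{O(\eta)}$. So nine conjugates of $g$ span a submodule of the first layer containing $a_0\mathfrak g$. Since $[\mathfrak g,\mathfrak g]\supset2\mathfrak g$, their $9^j$ iterated commutators span a submodule of the $j$th layer containing $(2a_0)^j\mathfrak g$.

Linear combinations of these generators with coefficients in $T'$ are represented by elements of $A^C$. So $A^C\cap K_{a^j}$ has density at least $q^{-O_j(\tau_1+\eta)}$ in the $j$th layer. Multiplying over $1\leq j<L^2$, we find that $A^C$ has density at least $|a|^{-6}q^{-O_L(\tau_1+\eta)}\geq q^{-\tau}$ modulo $a^{L^2}$, and hence modulo $q_b$.

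\emph{Step 3: small exponents.} By \cite{SG19}, the density of $A$ modulo $q_s$ is $\gg q^{-2\varepsilon}$. So $B=A^2\cap K_{q_1}$ has density at least $q^{-13/L^2}$ modulo $q_s$. Choose $d\mid q_s$ and a fiber of $G_{q_s}\to G_d$ to maximize $d^{-1/10}$ times the relative density of $\pi_{q_s}(B)$ in the fiber. Then $d\leq q^{130/L^2}$. Let $q'$ be the part of $q_s$ coprime to $30d$, so that $q_s/q'\leq(30d)^L\leq q^\tau$.

Let $\nu$ be the projection to $G_{q'}$ of the uniform measure on the part of $\pi_{q_s}(B)$ in the chosen fiber. By maximality, for each $r\mid q'$ the image of $\nu$ in $G_r$ is at most $r^{1/10}$ times the uniform measure. We now use quasirandomness, as in \cite{Gow08}. An irreducible representation of $G_{q'}$ of least level $r\in\N$ has dimension at least $r^{1/2}$. Indeed, for $p^j\|r$, one of its local factors at $p$ contains a character of the unipotent subgroup whose orbit under the diagonal subgroup has size at least $(p^j-p^{j-1})/2\geq p^{j/2}$. By Parseval's formula, $\nu$ acts on the representations of level $r$ with norm at most $r^{-1/5}$. Fourier inversion then shows that the density of $\nu^{*13}$ differs from $1$ by at most $\sum_{r\geq2}r^{1/10-11/5}<1$. Thus $\pi_{q'}(B^{13})=G_{q'}$.

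\emph{Step 4: gluing} (compare \cite{TZ23}). Every element of $G_{q'}$ is a product of four elementary matrices. Each of these is a commutator, since $6$ is invertible modulo $q'$. Commutators of elements of $K_r$ lie in $K_{r^2}$. Taking commutators $O(\log L)$ times, we find that $A^C\cap K_{q_b}$ surjects onto $G_{q'}$. With Step 2, this shows that $A^C$ has density at least $q^{-\tau}$ modulo $q'q_b$. As $q/(q'q_b)\leq q^{2\tau}$, its density modulo $q$ is at least $q^{-13\tau}$.
\end{proof}

\section{Local non-integrability and Dolgopyat's method}\label{sec:large}
In this section $\rho$ is any unitary representation. We complete the proof of Theorem~\ref{thm:spectral} by treating large $|b|$.

Let $\Sigma^\pm$ be the space of infinite sequences in $\cS^{\pm1}$. The map $(g_j)\mapsto\lim g_1\cdots g_ko$ sends it onto a dense subset of $\Lambda_\cS^\pm$. When a sequence appears as the argument of a function on the sphere, we mean its image. The cylinder $[w]$ has an image of diameter $O(e^{-\ell(w)})$. For a word $w$ of length $k$, put $\omega(w)=\kappa^ke^{-\delta\ell(w)}$. There are probability measures $\mu^\pm$ on $\Sigma^\pm$ with
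\[
\mu^\pm[w]\asymp\omega(w).
\]
To construct them, normalize $\omega$ on the words of length $k$. By (R3) and \eqref{eq:pressure}, the marginals on prefixes are $\asymp\omega$. Then let $k\to\infty$ along a subsequence, using dominated convergence.

Put $\Phi(x,y)=-2\log|x-y|$. For $x_i\in\Lambda_\cS^+$ and $y_i\in\Lambda_\cS^-$, the temporal distance is
\[
\varphi(x_1,x_2;y_1,y_2)=\Phi(x_1,y_1)-\Phi(x_2,y_1)-\Phi(x_1,y_2)+\Phi(x_2,y_2).
\]
It is M\"obius invariant. Since $\Phi$ is smooth near $\Lambda_\cS^+\times\Lambda_\cS^-$,
\begin{equation}\label{eq:upper}
|\varphi(x_1,x_2;y_1,y_2)|\ll|x_1-x_2||y_1-y_2|.
\end{equation}

\begin{lemma}[Local non-integrability]\label{lem:LNIC}
There are finite sets $\Sigma_0^\pm\subset\Sigma^\pm$ such that, for all words $w$ in $\cS$ and $w'$ in $\cS^{-1}$, some $x_1,x_2\in w\Sigma_0^+$ and $y_1,y_2\in w'\Sigma_0^-$ satisfy $|\varphi(x_1,x_2;y_1,y_2)|\gg e^{-\ell(w)-\ell(w')}$.
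\end{lemma}
\begin{proof}
By Lemma~\ref{lem:dense}(2), we can let $\Sigma_0^+$ code affinely independent points $\xi_0,\dots,\xi_n$, and let $\Sigma_0^-$ code two distinct points. Let $\eta_1,\eta_2\in\Lambda_\cS^-$ be the images of the latter under $w^{-1}w'$. Then $|\eta_1-\eta_2|\asymp e^{-\ell(w)-\ell(w')}$. By invariance, it suffices to show that $t=\max_i|\varphi(\xi_0,\xi_i;\eta_1,\eta_2)|$ is $\gg|\eta_1-\eta_2|$.

On the sphere, $|\xi-\eta|^2=2(1-\langle\xi,\eta\rangle)$. So there is $r\asymp1$ with $1-\langle\xi_i,\eta_1\rangle=r(1-\langle\xi_i,\eta_2\rangle)+O(t)$ for all $i$. Affine independence gives $1-r=O(t)$ and $\eta_1-r\eta_2=O(t)$, as required.
\end{proof}

\begin{proposition}\label{pro:FUP}
There is $c>0$ such that, for large $|b|$ and every bounded locally constant $f:\Sigma^-\to V$,
\[
\int\Big\|\int|x-y|^{-2(\delta+ib)}f(y)\,d\mu^-(y)\Big\|\,d\mu^+(x)\ll|b|^{-c}\|f\|_\infty.
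\]
\end{proposition}
\begin{proof}
Assume $\|f\|_\infty\leq1$. Let $M$ be a large constant, and choose $N\in\N$ with $\beta=|b|e^{-NM}\in[e^{-2M},e^{-M})$. Implied constants do not depend on $M$ unless indicated. A \emph{cell of level $j$} is a cylinder $[w]$, where $w$ is the shortest prefix of some sequence with $\ell(w)\geq jM$. The cells form nested partitions of $\Sigma^\pm$, and we regard the level as part of the data of a cell. Call the cell \emph{good} if $\ell(w)\leq jM+M/10$, and \emph{bad} otherwise. Let $n(I)$ be the number of bad cells of lower level which contain $I$.

\emph{Step 1: bad cells are rare.} The last letter $g$ of a bad cell has $\ell(g)>M/10$. Such a letter accounts for at most $11\ell(g)/M$ levels. Cells of level at most $N$ involve only the first $O(NM)$ letters. Let $X$ be the total length of the letters longer than $M/10$ among these. The conditional law of each letter, given the previous ones, is $O(\omega)$. Also $\sum_{g\in\cS}\omega(g)e^{t\ell(g)}<\infty$ for $t=\delta-\delta_1$. Hence $\int e^{tX}d\mu^\pm\leq e^{o(1)NM}$ as $M\to\infty$. For large $M$, Markov's inequality shows that the cells of level $N+1$ with $n(I)>N/4$ have total measure at most $e^{-N}$. At a cost of $O(e^{-N})$, we may assume that $f$ vanishes on these cells in $\Sigma^-$.

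\emph{Step 2: passing between scales.} For each cell $J\subset\Sigma^-$, choose $y_J\in J$ and define
\[
F_J(x)=\frac1{\mu^-(J)}\int_Je^{ib(\Phi(x,y)-\Phi(x,y_J))}|x-y|^{-2\delta}f(y)\,d\mu^-(y)\qquad(x\in\Lambda_\cS^+).
\]
Let $J$ have level $j$, and let its children $J'$ have relative measures $p_{J'}$. Then
\begin{equation}\label{eq:recursion}
F_J=\sum_{J'}p_{J'}e^{ib(\Phi(\cdot,y_{J'})-\Phi(\cdot,y_J))}F_{J'}.
\end{equation}
By \eqref{eq:upper}, the exponential factors have Lipschitz constant at most $C_0|b|e^{-jM}$. For a cell $I\subset\Sigma^+$, put
\[
A(I,J)=\max\Big(\sup_I\|F_J\|,\ \frac{\Lip(F_J|_I)}{4C_0|b|e^{-jM}}\Big).
\]
Let $I$ have level $i=N-j$ and children $I'$, and put $\bar A=\sum p_{J'}A(I,J')$. Since $e^{-M}\leq1/4$, \eqref{eq:recursion} gives
\begin{equation}\label{eq:trivial}
A(I',J)\leq\max\Big(\sup_{I'}\|F_J\|,\ \bar A/2\Big)\leq\bar A.
\end{equation}
We claim that there is $\eta=\eta(M)>0$ such that, if $I$ and $J$ are good,
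\begin{equation}\label{eq:gain}
\sum_{I'}p_{I'}A(I',J)^2\leq(1-\eta)\sum_{J'}p_{J'}A(I,J')^2.
\end{equation}

Lemma~\ref{lem:LNIC} gives points in children $I_1,I_2$ of $I$ and $J_1,J_2$ of $J$. These children have relative measure at least some $p=p(M)>0$, because $\Sigma_0^\pm$ are finite. By \eqref{eq:upper}, moving the points within the children changes $b\varphi$ by $O(\beta e^{-M})$. So for large $M$ and all $x_1\in I_1$, $x_2\in I_2$,
\begin{equation}\label{eq:phase}
\beta e^{-M/5}\ll|b\varphi(x_1,x_2;y_{J_1},y_{J_2})|\leq1.
\end{equation}
Normalize $\sum p_{J'}A(I,J')^2=1$, and suppose that \eqref{eq:gain} fails with $\eta'=\sqrt\eta/p$ small. By \eqref{eq:trivial}, there are $x_t\in I_t$ with $\|F_J(x_t)\|^2>1-\eta/p$, for $t=1,2$. The vectors averaged in \eqref{eq:recursion} at $x_t$ therefore have variance at most $\eta/p$. So do the numbers $A(I,J')$, because $\bar A\geq\|F_J(x_t)\|$. In each case the terms indexed by $J_1,J_2$ are within $\eta'$ of the mean. Writing $\psi_t=b(\Phi(x_t,y_{J_1})-\Phi(x_t,y_{J_2}))$, we obtain, for $t,u\in\{1,2\}$,
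\[
\|e^{i\psi_t}F_{J_1}(x_t)-F_{J_2}(x_t)\|\leq2\eta',\qquad\|F_{J_1}(x_1)\|\geq\tfrac12,\qquad A(I,J_u)\leq2.
\]
The last inequality gives $\|F_{J_u}(x_1)-F_{J_u}(x_2)\|\ll\beta e^{-M}$. Hence $|e^{i\psi_1}-e^{i\psi_2}|\ll\eta'+\beta e^{-M}$. This contradicts \eqref{eq:phase} if $M$ is large and $\eta'\leq e^{-3M}$, and \eqref{eq:gain} follows.

\emph{Step 3: iteration.} Summing over cells $I$ of level $i$ and $J$ of level $N+1-i$, put
\[
E_i=\sum_{I,J}\mu^+(I)\mu^-(J)e^{\eta(n(J)-n(I))}A(I,J)^2.
\]
By \eqref{eq:trivial}, inequality \eqref{eq:gain} holds for all pairs if $1-\eta$ is replaced by $e^{-\eta+r\eta}$, where $r$ is the number of bad cells among $I,J$. This gives $E_{i+1}\leq e^{-\eta}E_i$. For $J$ of level $N+1$ we have $A(\Sigma^+,J)\ll_M1$, and $F_J=0$ unless $n(J)\leq N/4$. So $E_0\ll_Me^{\eta N/4}$, and $E_{N+1}\ll_Me^{-3\eta N/4}$. Thus the integral of $\|F_{\Sigma^-}\|^2$ over the cells of level $N+1$ with $n(I)\leq N/4$ is $\ll_Me^{-\eta N/2}$. The remaining cells contribute $O(e^{-N})$. Since $N\asymp_M\log|b|$, the proposition follows.
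\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:spectral}]
Let $s=\delta+ib$, let $k\asymp\log|b|$ satisfy $\theta^k\ll|b|^{-2}$, and let $\|H\|_b\leq1$. For $z\in D$ we have $\|\cM_s^{2k}H(z)\|\ll\sum_{v\in\cS^k}\omega(v)\|\cM_s^kH(vz)\|$. By \eqref{eq:mobius},
\[
\cM_s^kH(vz)=\sum_{u\in\cS^k}\{vz,u^{-1}o\}^{-2s}\kappa^k(1-|uo|^2)^s\rho(u)^{-1}H(uvz).
\]
Replace $H(uvz)$ by $H(uo)$. In the first factor, replace $vz$ by any $x\in[v]$ and $u^{-1}o$ by any $y\in[u^{-1}]$. The total error is $O(|b|\theta^k)$. Now apply Proposition~\ref{pro:FUP} to the bounded function which equals $\kappa^k(1-|uo|^2)^s\rho(u)^{-1}H(uo)/\mu^-[u^{-1}]$ on $[u^{-1}]$. We get $\|\cM_s^{2k}H\|_\infty\ll|b|^{-c}$, and \eqref{eq:LY} gives $\|\cM_s^{3k}\|_b\ll|b|^{-c}$.

Keep $b$ and $k$ fixed. The last estimate holds on the segment $\Re s=\delta$, $|\Im s-b|\leq1$. On the rectangle $\delta_1\leq\Re s\leq\delta+1$, $|\Im s-b|\leq1$, \eqref{eq:LY} gives $\|\cM_s^j\|_b\leq|b|^{O(1)}$ for $j\leq3k$. Apply the two-constants theorem to the subharmonic function $\log\|\cM_s^{3k}\|_b$ on each side of the segment. It yields $\epsilon_0>0$, independent of $b$, such that $\|\cM_{\sigma+ib}^{3k}\|_b\leq1/2$ for $|\sigma-\delta|\leq\epsilon_0$ and large $|b|$. Therefore
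\[
(1-\cM_s)^{-1}=(1-\cM_s^{3k})^{-1}\sum_{j<3k}\cM_s^j
\]
has norm at most $|b|^{O(1)}$ there. For $\sigma\geq\delta+\epsilon_0$ use \eqref{eq:LY}. Bounded frequencies were treated in Section~\ref{sec:small}.
\end{proof}

\section{From the spectral bounds to the count}\label{sec:count}
\subsection{Proof of Theorem~\ref{thm:main}}
By Theorem~\ref{thm:coding}, it suffices to prove \eqref{eq:main} for a Zariski dense semigroup with a renewal decomposition. Put $z_0=\gamma_0o$. By \eqref{eq:mobius},
\[
t(\gamma):=|\gamma'(z_0)|^{-1}=\frac{\|\gamma\gamma_0\|^2+2}{\|\gamma_0\|^2+2}.
\]
So the norm condition in \eqref{eq:main} is exactly $t(\gamma)\leq T$, where $T=cR^2+O(1)$ with $c>0$.

Let $\rho$ be the trivial character or the right regular representation on $L^2_0(\Omega)$. Theorem~\ref{thm:spectral} applies to both, by Theorem~\ref{thm:expansion}. Let $\|v\|\leq1$ and $\|F\|_{\Lip}\leq1$, and put
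\[
\mathcal D(s)=\sum_{\gamma\in\Gamma}t(\gamma)^{-s}F(\gamma z_0)\rho(\gamma)^{-1}v,\qquad H_s(z)=\sum_{p\in\cP}|p'(z)|^sF(pz)\rho(p)^{-1}v.
\]
For $\delta_1\leq\sigma\leq\delta+1$, the function $H_s\in\Lip(D,V)$ is holomorphic in $s$ with norm $O(1+|b|)$. Choose $k_0$ so large that $\cS^{k_0}\cT z_0\subset D_0$. By (R1) and the chain rule,
\[
\mathcal D(s)=\mathcal D_0(s)+\kappa^{k_0+1}\sum_{u\in\cS^{k_0}\cT}|u'(z_0)|^s\rho(u)^{-1}\big((1-\cM_s)^{-1}H_s\big)(uz_0),
\]
where the sum is over words. The term $\mathcal D_0$ comes from $\cE$ and from $k<k_0$, and it converges absolutely for $\sigma\geq\delta_1$.

Thus $\mathcal D$ continues to $\sigma\geq\delta-\epsilon_0$ with polynomial growth, of a degree independent of $\gamma_0$. It is holomorphic there for nontrivial $\rho$. For trivial $\rho$ and $v=1$, its only singularity is a simple pole at $\delta$, with residue $m_0(F)=\lim_{\sigma\downarrow\delta}(\sigma-\delta)\mathcal D(\sigma)$. This formula and \eqref{eq:pressure} show that $m_0$ is a nonzero finite measure on $\Lambda^+$.

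For $\eta\in(0,1]$, take a smooth cutoff $1_{[0,1]}\leq\psi\leq1_{[0,1+\eta]}$ with $\psi^{(j)}\ll_j\eta^{-j}$. Its Mellin transform is $O_j(\eta^{-j}|s|^{-j-1})$ in our strip and equals $1/\delta+O(\eta)$ at $\delta$. Mellin inversion and a shift of the contour give, for a fixed $j$,
\[
\sum_{\gamma\in\Gamma}\psi\Big(\frac{t(\gamma)}T\Big)F(\gamma z_0)\rho(\gamma)^{-1}v=1_{\rho=1}\frac{m_0(F)}\delta T^\delta v+O\big(\eta T^\delta+\eta^{-j}T^{\delta-\epsilon_0}\big).
\]
Apply this with $F=1$ and trivial $\rho$ at $(1+\eta)^{\pm1}T$. It shows that the same error bounds the number of $\gamma$ with $T<t(\gamma)\leq(1+\eta)T$. So we may replace $\psi$ by $1_{[0,1]}$. Taking $\eta=T^{-\epsilon}$ with $\epsilon=\min(1,\epsilon_0/(j+1))$ makes the error $O(T^{\delta-\epsilon})$.

Finally, $\pi_q(\Gamma)=\pi_q(\Delta)$, since a subsemigroup of a finite group is a subgroup. After rescaling, the functions of mean zero in $\ell^2(\pi_q(\Delta))$ form a subrepresentation of $L^2_0(\Omega)$. In $\ell^2(\pi_q(\Delta))$, the element $\gamma^{-1}$ sends $1_{\{e\}}$ to $1_{\{\pi_q(\gamma)\}}$. Write $1_{\{e\}}$ as the constant $1/\#\pi_q(\Gamma)$ plus a function of mean zero. Both have norm at most $1$. Applying the two estimates to them gives \eqref{eq:main} with $m=c^\delta m_0/\delta$. \qed

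\subsection{Proof of Theorem~\ref{thm:CF}}
We describe points in the upper half space model, while $|g'|$ still refers to the ball model. The map $g_a$ extends $z\mapsto1/(z+a)$. It sends $\{\Re z\geq0\}$ into the compact set $D'=\{\Re z\geq0,\ |z|\leq1\}$. Its inverse sends $\{\Re z\leq0\}$ into $\{\Re z\leq-1\}$. By \eqref{eq:cancel}, property (R3) holds for $\cS=\{g_ag_{a'}\}$ and $\cP=\cT=\{e\}$. The semigroup $\Gamma_{\mathcal A}$ is free on $\cS$, since this is so for finite alphabets \cite[Section 2]{Sar21}. Thus (R1) and (R2) hold with $\cE=\varnothing$ and $\kappa=1$. Since $\|g_ag_{a'}\|\asymp|aa'|$, the critical exponent of $\cS$ is $\theta_{\mathcal A}$. So if $\delta>\theta_{\mathcal A}$, we have a renewal decomposition, and the preceding proof applies.

Conversely, suppose that \eqref{eq:main} holds for $q=1$ and $\gamma_0=e$, but that $\delta=\theta_{\mathcal A}$. For $F\in\Lip(D')$ and $\Re s>\delta$, put
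\begin{gather*}
\nu_s(F)=\sum_{\gamma\in\Gamma_{\mathcal A}}|\gamma'(o)|^sF(\gamma o),\qquad\mathcal L_sF=\sum_{a\in\mathcal A}|g_a'|^sF\circ g_a,\\
\zeta(s)=\sum_{a\in\mathcal A}|a|^{-2s}.
\end{gather*}
By Lipschitz extension and partial summation, the functional $(s-\delta)\nu_s$ continues holomorphically to a neighborhood of $\delta$. Its value there is a positive multiple of $m$.

We have $|g_a'(z)|=|z+a|^{-2}|z+o|^2|g_az+o|^{-2}$. So, in $\Lip(D')$ and locally uniformly in $s$,
\[
|g_a'|^sF\circ g_a=|a|^{-2s}\big(P_sF+O(\|F\|_{\Lip}/|a|)\big),\qquad P_sF(z)=F(0)|z+o|^{2s}.
\]
Hence $\mathcal L_s=\zeta(s)P_s+K_s$, with $K_s$ holomorphic near $\delta$. Freeness gives $\nu_s(1)=1+\nu_s(\mathcal L_s^21)$. Therefore $u=\zeta(s)$ is a root of
\[
\Psi(s,u)=(s-\delta)\Big(1-\nu_s(1)+\nu_s\big((uP_s+K_s)^21\big)\Big).
\]
This is a quadratic polynomial in $u$ whose coefficients are holomorphic near $\delta$. At $\delta$, its leading coefficient is a positive multiple of $m(P_\delta^21)>0$. So $\zeta(s)$ stays bounded as $s\downarrow\delta$, and the series for $\zeta(\delta)$ converges. Moreover $\partial_u\Psi(\delta,\zeta(\delta))$ is a positive multiple of $m\big((P_\delta\mathcal L_\delta+\mathcal L_\delta P_\delta)1\big)>0$. By the implicit function theorem, $\zeta$ continues holomorphically across $\delta=\theta_{\mathcal A}$. This contradicts Landau's theorem that a Dirichlet series with nonnegative coefficients is singular at its abscissa of convergence. \qed

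\end{document}
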